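\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}

\begin{document}
\title{Parabolic averages of fractal measures in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We find the optimal decay rate of the $L^2$ average, over a large paraboloid in $\RR^3$, of the Fourier transform of an $\alpha$-dimensional measure, for $7/4\le\alpha\le2$. The rate is $(\alpha+2)/3$. Consequently, for $1/3\le s<3/8$, the largest dimension of a divergence set for the Schr\"odinger equation with data in $H^s(\RR^2)$ is $4-6s$. The proof uses decoupling, the Ren--Wang Furstenberg theorem at narrow angular scales, and multilinear Kakeya from the first broad scale onwards.
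\end{abstract}

\section{Introduction}
Let $\Sigma\subset\RR^3$ be a compact smooth surface of positive Gaussian curvature, possibly with boundary. Define $\beta(\alpha,\Sigma)$ to be the supremum of the numbers $\beta$ for which
\[
\int_\Sigma|\widehat\mu(R\xi)|^2\,d\xi\le C_\beta R^{-\beta},\qquad R\ge1,
\]
for all positive measures $\mu$ on the unit ball with $\mu(B_r)\le r^\alpha$ for every ball $B_r$ of radius $r$. The study of this exponent goes back to Mattila \cite{M}, and its planar analogue was computed by Wolff \cite{W1}. We are interested in the truncated paraboloid $P^2$.

\begin{prob}\label{mainProb}
Determine $\beta(\alpha,P^2)$ for $1<\alpha<2$.
\end{prob}

The answer is known outside this interval. It is $\alpha$ when $\alpha\le1$ \cite{M}, and $2\alpha/3$ when $2\le\alpha<3$ \cite{DZ,Du}. Inside the interval, the best bounds we know of are
\[
\max\{1,\,2\alpha/3\}\le\beta(\alpha,P^2)\le(\alpha+2)/3.
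\]
The lower bound is due to Mattila and to Du, Guth, Ou, Wang, Wilson, and Zhang \cite{DGOWWZ}, and the upper bound to Du \cite{Du}. We close the gap for $\alpha\ge7/4$.

\begin{thm}\label{decayThm}
If $7/4\le\alpha\le2$, then $\beta(\alpha,\Sigma)\ge(\alpha+2)/3$. Equality holds for $\Sigma=P^2$.
\end{thm}

The theorem also improves the known decay of spherical averages, though we do not claim that it is sharp for the sphere. For $1<\alpha<7/4$ we do not solve Problem \ref{mainProb}. There our result gives only $\beta(\alpha,\Sigma)\ge\alpha-1/2$, which improves on the bounds above when $\alpha>3/2$.

Let $d(s)$ be the supremum, over $f\in H^s(\RR^2)$, of the Hausdorff dimension of the set where $e^{it\Delta}f(x)$ fails to converge to $f(x)$ as $t\to0$. We use the pointwise conventions of \cite{BBCR}, where it is shown that $d(s)=2-2s$ for $1/2\le s\le1$. Du, Guth, and Li \cite{DGL} proved almost everywhere convergence for $s>1/3$, and the bound $d(s)\le3-3s$ is known for $1/3<s<1/2$; see \cite{DZ}. Luc\`a and Rogers \cite{LR} proved that $d(s)\ge4-6s$ for $1/3\le s<3/8$. We show that their examples are optimal.

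\begin{cor}\label{schrodCor}
If $1/3\le s<3/8$, then $d(s)=4-6s$.
\end{cor}

Both statements come from a weighted extension estimate. Let $\phi$ be smooth, with positive definite Hessian, near a compact set $U\subset\RR^2$, and put
\[
Ef(x,t)=\int_Ue^{2\pi i(x\cdot\xi+t\phi(\xi))}f(\xi)\,d\xi.
\]

\begin{thm}\label{weightedThm}
Let $7/4\le\alpha\le2$, $\eps>0$ and $R\ge1$. Let $\mu$ be a positive measure on $B(0,R)\subset\RR^3$ with $\mu(B_r)\le r^\alpha$ for all balls of radius $r\ge1$. Then
\[
\int|Ef|^2\,d\mu\le C(\phi,\eps)\,R^{\frac{2(\alpha-1)}3+\eps}\,\|f\|_2^2.
\]
\end{thm}

Our starting point is Zahl's proof of Oberlin's conjecture on unions of lines \cite{Z}. That proof needs only a ball condition. It follows the tubes through a point down the angular scales for as long as they are narrow, in the sense of Bourgain and Guth \cite{BG}. At the first broad scale it rescales, and a single application of multilinear Kakeya controls all the remaining scales. We apply this scheme to wave packets. The Ren--Wang theorem \cite{RW} handles the narrow scales. It also supplies an extra gain at the broad scales, which pays for the weaker decoupling available there. The resulting incidence estimate is proved in Section \ref{incSec}, and is combined with decoupling in Section \ref{decSec}. Theorem \ref{decayThm} and Corollary \ref{schrodCor} are deduced in Section \ref{finalSec}.

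Several other ideas are borrowed. The pairing of decoupling with Furstenberg estimates is due to Wang and Wu \cite{WW}. Our iteration of decoupling is modelled on Wolff's \cite{W2} and on refined decoupling \cite{GIOW}. Multiscale decompositions like the one in Lemma \ref{planarLem} appear in \cite{OS1,RW}, and reductions to the plane by projecting and slicing appear in \cite{Ch,CS}. Lemma \ref{localLem} is a simple relative of the spread-out Furstenberg estimates of \cite{OS2,CSWZ}, which we do not use.

\section{An incidence estimate for points and lines}\label{incSec}
Throughout this section we consider sequences of finitely valued random variables, indexed by a scale $\delta\to0$. Logarithms are to base $1/\delta$. We write $\iota(U|V)$ for $-\log\PP(U=u\,|\,V=v)$, evaluated at $(u,v)=(U,V)$. Its mean is the conditional entropy $H(U|V)$, and $I$ denotes mutual information. The notation $A\succeq B$ means that $\PP(A<B-\eta)\to0$ for every $\eta>0$. The following facts are consequences of Markov's inequality.
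\begin{enumerate}
\item[(i)] $\iota(U|V)\succeq\iota(U|V,W)$, and the exceptional probability is at most $\delta^\eta$.
\item[(ii)] If $U$ has at most $\delta^{-c}$ possible values given $V$, then $c\succeq\iota(U|V)$.
\item[(iii)] Conditioning on an event of probability $\delta^{o(1)}$ changes $\iota(U|V)$ by $o(1)$, with conditional probability $1-o(1)$.
\item[(iv)] If $\PP(\Omega)\to1$ and always $\PP(\{U=u\}\cap\Omega\,|\,V)\le\delta^c$, then $\iota(U|V)\succeq c$.
\end{enumerate}
Two variables are \emph{equivalent} if each determines the other up to $\delta^{-o(1)}$ possibilities. By (i), (ii) and the chain rule, equivalent variables can be interchanged at a cost $o(1)$. If $U$ is vector valued, then $U_r$ is the dyadic cube of side $\sim\delta^r$ containing $U$, which we identify with its lower corner.

A \emph{configuration} in $\RR^{d+1}$, $d\in\{1,2\}$, consists of a bounded random point $p=(x,t)$, a bounded random slope $\omega\in\RR^d$, and an auxiliary variable $Z$. The line through $p$ with slope $\omega$ has parameters $\ell=(x-t\omega,\omega)$. We seek lower bounds for
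\[
\cI=\liminf I(p_1;\ell_1|Z)
\]
under the following conditions, which are required for all $0\le r\le1$. Here $0<\sigma\le1$ and $m$ is continuous.
\[
(\mathrm T_\sigma)\quad\iota(t_r|\ell_1,Z)\succeq\sigma r,\qquad\qquad
(\mathrm D_m)\quad\iota(\omega_r|p_1,Z)\succeq m(r).
\]

Rescaling takes the following form. For $v,y\ge0$ with $v+y\le1$, let
\[
V_{v,y}=\big(\omega_y,\ t_v,\ (x-t\omega_y)_{v+y}\big).
\]
This specifies a tube of length $\delta^v$ and width $\delta^{v+y}$ containing $p$. It is a function of $(p,\omega_y)$, and $(\ell_1,t_v)$ determines it up to $O(1)$ possibilities. Also $V_{0,y}$ is equivalent to $\ell_y$. Suppose $v+y+\eps\le1$. Shear and dilate the tube to the unit cube, so that the slope becomes $\delta^{-y}(\omega-\omega_y)$. The result is a configuration at scale $\delta^\eps$ with auxiliary variable $(Z,V_{v,y})$, which we call the \emph{window} $W(v,y,\eps)$. Given the auxiliary variable, its discretized point and line are equivalent to $V_{v+\eps,y}$ and $V_{v,y+\eps}$ respectively.

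We quote two theorems. A family of $\delta$-squares in a bounded set is a $(\delta,s,C)$-set if each square of side $r\ge\delta$ contains at most a fraction $Cr^s$ of the family. The first theorem is the point-line dual of \cite[Theorem 4.1]{RW}.

\begin{thm}\label{RWThm}
Let $\sigma\in(0,1]$, $\tau\in(0,2]$ and $\eps>0$, and put $f(\tau)=\min\{\tau,(\sigma+\tau)/2,1\}$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal L$ be a $(\delta,\tau,\delta^{-\eta})$-set of parameters of planar lines. For $\ell\in\mathcal L$, let $\mathcal P(\ell)$ be a $(\delta,\sigma,\delta^{-\eta})$-set of $\sim N$ squares within $O(\delta)$ of $\ell$. Then $\#\bigcup_\ell\mathcal P(\ell)\ge\delta^{\eps-f(\tau)}N$.
\end{thm}

The second is the multilinear Kakeya theorem \cite{BCT,G}, in the form given by Carbery and Valdimarsson \cite{CV}.

\begin{thm}\label{CVThm}
Let $\{T\}$ be $\delta$-tubes in $\RR^3$ with directions $u_T$ and weights $w_T\ge0$, where $\sum w_T=1$. Then
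\[
\int\Big(\sum_{T_1,T_2,T_3}|u_{T_1}\wedge u_{T_2}\wedge u_{T_3}|\prod_{i=1}^3w_{T_i}\chi_{T_i}\Big)^{1/2}\lesssim\delta^3.
\]
\end{thm}

\begin{lem}\label{planarLem}
If a configuration in $\RR^2$ satisfies $(\mathrm T_\sigma)$ and $(\mathrm D_m)$, and $m(r)>0$ for $r>0$, then
\begin{equation}\label{planarBd}
\cI\ge\min_{0\le r\le1}\big(m(r)+\sigma r+1-r\big).
\end{equation}
\end{lem}
\begin{proof}
Let $X=\iota(p_1|Z)-\iota(p_1|\ell_1,Z)$. Its mean is $I(p_1;\ell_1|Z)$, and its negative part has mean $o(1)$. So $X\succeq c$ implies $\cI\ge c$.

We first prove that
\begin{equation}\label{RWEntropy}
(\mathrm T_\sigma)\ \text{ and }\ \iota(\ell_r|Z)\succeq\tau r\ \ (0\le r\le1)\quad\Longrightarrow\quad X\succeq f(\tau).
\end{equation}
Suppose not. Pass to a subsequence, fix a suitable value of $Z$, and pigeonhole. We obtain $\eps>0$ and a set $G$ of pairs $(p_1,\ell_1)$, of probability $\delta^{o(1)}$, on which $X\le f(\tau)-\eps$, both hypotheses hold up to $o(1)$ for all $r$, and
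\[
\PP(\ell_1)\sim q_1,\qquad\PP(p_1|\ell_1)\sim q_2,\qquad\PP(p_1)\sim q_3.
\]
Discard the lines with $\PP(G|\ell_1)<\PP(G)/2$, and pigeonhole the number of points on each line. There remain $\delta^{o(1)}/q_1$ lines, and they form a $(\delta,\tau,\delta^{-o(1)})$-set. Each carries a $(\delta,\sigma,\delta^{-o(1)})$-set of $\delta^{o(1)}/q_2$ points. There are $O(1/q_3)$ points in all, so Theorem \ref{RWThm} gives $\log(q_2/q_3)\ge f(\tau)-o(1)$. This contradicts the bound on $X$.

Now suppose that \eqref{planarBd} fails. Along a subsequence, $X$ is smaller than the right side by a fixed amount with probability $\gtrsim1$. The functions $r\mapsto\iota(\ell_r|Z)$ and $r\mapsto\iota(\ell_r|p_1,Z)$ are nondecreasing and, by (ii), asymptotically Lipschitz. By compactness, we can condition on a subevent on which they converge uniformly to deterministic functions $g$ and $n$. The probability of this subevent may be taken to tend to zero as slowly as we like, so the hypotheses survive by (iii). In particular $n\ge m$. Put $\Phi=g-n$, so that $\Phi(r)=\lim I(p_1;\ell_r|Z)$. It suffices to show that $\Phi(1)$ is at least the right side of \eqref{planarBd}.

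Let $g_*$ be the greatest convex minorant of $g$, and call $r$ a contact point if $g(r)=g_*(r)$. If $r$ is a contact point and $r'>r$, then \eqref{RWEntropy} applied to $W(0,r,r'-r)$ gives
\[
\Phi(r')-\Phi(r)\ge f\big(g_*'(r+)\big)(r'-r).
\]
Use this on each interval complementary to the contact set, and let $r'\to r$ on the contact set itself. Since $\Phi$ is Lipschitz, we get $\Phi(r')-\Phi(r)\ge\int_r^{r'}f(g_*')$ for any two contact points $r<r'$.

If $g_*'(0+)<\sigma$, there is a contact point $r>0$ with $g_*'\le\sigma$ on $[0,r]$. Then $\Phi(r)\ge g(r)$, which contradicts $n(r)>0$. Hence $g_*'\ge\sigma$. Let $r$ maximize $(2-\sigma)r-g(r)$. This is a contact point, with $g_*'\le2-\sigma$ to its left and $g_*'\ge2-\sigma$ to its right. Therefore $2\Phi(r)\ge g(r)+\sigma r$, that is, $\Phi(r)\ge n(r)+\sigma r$. Also $\Phi(1)-\Phi(r)\ge1-r$. Adding these completes the proof.
\end{proof}

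The next three lemmas concern configurations in $\RR^3$.

\begin{lem}\label{projLem}
Assume $(\mathrm T_\sigma)$ and $(\mathrm D_m)$, with $m(r)>0$ for $r>0$. Then \eqref{planarBd} holds. If $m(r)=\nu r$ with $\nu>1$, then $\cI\ge1+\min\{1,\nu-1+\sigma\}$.
\end{lem}
\begin{proof}
Let $\theta$ be uniform on a $\delta$-net of $S^1$, independent of everything else, and adjoin it to $Z$. Let $\ell^\theta$ and $\ell^\perp$ be the images of $\ell$ under $(x,t)\mapsto(\theta\cdot x,t)$ and $(x,t)\mapsto(\theta^\perp\cdot x,t)$.

After removing an event of probability $o(1)$, the conditional law $\rho$ of $\omega$ given $(p_1,Z)$ assigns mass at most $\delta^{m(r)-o(1)}$ to every ball of radius $\delta^r$. For $r_0\le r$, a dyadic decomposition in $|\omega-\omega'|$ gives
\begin{equation}\label{marstrand}
\mathbb E_\theta\,\rho\{\omega':|\theta\cdot(\omega-\omega')|\lesssim\delta^r,\ |\omega-\omega'|\lesssim\delta^{r_0}\}\le\max_{r_0\le r'\le r}\delta^{m(r')+r-r'-o(1)}.
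\end{equation}
Take $r_0=0$. By Markov's inequality and (iv), the configuration with line $\ell^\theta$ satisfies $(\mathrm D_{\tilde m})$, where $\tilde m(r)=\min_{r'\le r}(m(r')+r-r')$. It also satisfies $(\mathrm T_\sigma)$, by (i). Replacing $m$ by $\tilde m$ does not decrease the right side of \eqref{planarBd}, so Lemma \ref{planarLem} gives the first claim.

If $m(r)=\nu r$ with $\nu>1$, this argument shows that $I(p_1;\ell^\theta_1|Z)\ge1-o(1)$. Use \eqref{marstrand} with $r=1$, and note that $(\theta\cdot\omega)_1$ has $O(\delta^{-1})$ values. We obtain
\[
\iota\big(\omega_{r_0}\,\big|\,(\theta\cdot\omega)_1,p_1,Z\big)\succeq(\nu-1)r_0.
\]
Thus Lemma \ref{planarLem} applies to $\ell^\perp$ with auxiliary variable $(Z,\ell^\theta_1)$. It gives $I(p_1;\ell^\perp_1|\ell^\theta_1,Z)\ge\min\{1,\nu-1+\sigma\}-o(1)$. The chain rule finishes the proof.
\end{proof}

\begin{lem}\label{triLem}
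Assume $(\mathrm T_\sigma)$. Suppose that three conditionally independent copies of $\omega$ given $(p_1,Z)$ span a triangle of area at least $\delta^{o(1)}$, with probability $1-o(1)$. Then $\cI\ge2\sigma$.
\end{lem}
\begin{proof}
Condition on $Z$. For a $\delta$-cube $Q$, let
\[
\Psi(Q)=\sum\PP(\ell^1)\PP(\ell^2)\PP(\ell^3)\big(|u^1\wedge u^2\wedge u^3|+\delta^2\big).
\]
The sum is over triples of values of $\ell_1$ that pass within $O(\delta)$ of $Q$, and $u^i$ is the direction of $\ell^i$. Theorem \ref{CVThm} gives $\sum_Q\Psi(Q)^{1/2}\lesssim1$; the term $\delta^2$ contributes $O(1)$ because each line meets $O(\delta^{-1})$ cubes. By Jensen's inequality,
\[
H(p_1)+\tfrac12\mathbb E\log\Psi(p_1)\le o(1).
\]
Next write $\Psi(Q)$ as at least an expectation over triples drawn from $\PP(\,\cdot\,|p_1=Q)$, and apply Jensen's inequality again. After averaging over $Z$, this gives $\mathbb E\log\Psi(p_1)\ge-3I(p_1;\ell_1|Z)-o(1)$. Hence $H(p_1|Z)\le\frac32I(p_1;\ell_1|Z)+o(1)$, which rearranges to
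\[
I(p_1;\ell_1|Z)\ge2H(p_1|\ell_1,Z)-o(1)\ge2\sigma-o(1).\qedhere
\]
\end{proof}

We can improve on Lemma \ref{triLem} when the slopes are quantitatively far from collinear and nearly independent of the point.

\begin{lem}\label{localLem}
Let $0<g\le1$. Assume $(\mathrm T_{1/2})$, $(\mathrm D_m)$ with $m(r)=2gr$, and $I(\omega_1;p_1|Z)\to0$. Let $b$ be a conditionally independent copy of $\omega_1$ given $(p_1,Z)$, and put $e=(\omega-b)/|\omega-b|$. If $\iota(e_r|p_1,Z,b)\succeq gr$ for $0\le r\le1$, then $\cI\ge1+g$.
\end{lem}
\begin{proof}
If $g>1/2$, Lemma \ref{projLem} gives $\cI\ge1+\min\{1,2g-\frac12\}\ge1+g$. Suppose that $g\le1/2$, and suppress $Z$ from the notation.

Let $q=x-tb\in\RR^2$ be the projection of $p$ along $(b,1)$. The pair $(q_1,b)$ is equivalent to a conditionally independent copy of $\ell_1$ given $p_1$. Hence
\[
H(p_1)\ge H(q_1|b)+H(p_1|q_1,b)=H(q_1|b)+H(p_1|\ell_1)+o(1).
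\]
It therefore suffices to show that $H(q_1|b)\ge1+g-o(1)$.

By conditional independence,
\[
I(p_1;b|\ell_1)\le H(b)-H(b|p_1)+o(1)=o(1).
\]
So the variable $\iota(t_r|\ell_1)-\iota(t_r|\ell_1,b)$ has mean $o(1)$, as does its negative part. It follows that $\iota(t_r|\ell_1,b)\succeq r/2$.

The projection of $\ell$ is a planar line $\ell^b$ through $q$ with direction $e$. By $(\mathrm D_m)$, we have $|\omega-b|\ge\delta^{o(1)}$ with probability $1-o(1)$. Use the coordinate in which $e$ is larger as the time variable in the plane, and adjoin this choice and $b$ to $Z$. Along $\ell$, the new time is an affine function of $t$ whose derivative has size $\delta^{o(1)}$. The planar configuration thus satisfies $(\mathrm T_{1/2})$, and $(\mathrm D_m)$ with $m(r)=gr$. Lemma \ref{planarLem} now gives
\[
H(q_1|b)=I(q_1;\ell^b_1|b)+H(q_1|\ell^b_1,b)\ge(g+\tfrac12)+\tfrac12-o(1).\qedhere
\]
\end{proof}

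We can now prove the main estimate of this section. The function $M$ measures how the slopes through a point branch, and $\Gamma$ measures how broad that branching is.

\begin{prop}\label{incProp}
Let $1/2<\sigma\le1$. Let $S,M,\Gamma$ be nondecreasing Lipschitz functions on $[0,1]$ that vanish at $0$. Assume that $S(r)\ge\sigma r$, that $\Gamma'\le1$, and that $M-2\Gamma$ is nondecreasing. Suppose a configuration in $\RR^3$ satisfies the following for all $y,r\ge0$ with $y+r\le1$.
\begin{enumerate}
\item[(a)] $\iota(t_r|\ell_1,Z)\to S(r)$ in probability.
\item[(b)] $\iota(\omega_{y+r}|p,\omega_y,Z)\succeq M(y+r)-M(y)$.
\item[(c)] Let $b$ be a point of the square $\omega_y$, sampled from a distribution that depends only on $(p,\omega_y,Z)$. If $\log|\omega-b|\succeq-y$, then $e=(\omega-b)/|\omega-b|$ satisfies
\[
\iota(e_r|p,\omega_y,Z,b)\succeq\Gamma(y+r)-\Gamma(y).
\]
\end{enumerate}
Then there are $0\le y_0\le y_1\le1$ such that, along a subsequence,
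\begin{equation}\label{incBd}
\lim I(p;\ell_1|\ell_{y_0},Z)\ge M(y_1)+\sigma(y_1-y_0)+1-y_1+\Gamma(1).
\end{equation}
\end{prop}
\begin{proof}
The entropies below are asymptotically Lipschitz in their parameters, so we may assume that they all converge. Let $I_v(y)=\lim I(p;V_{v,y}|Z)$. This is nondecreasing and Lipschitz in $y$. Moreover $|I_v-I_0|\le3v$, and
\begin{equation}\label{windowBd}
I_v(y+\eps)-I_v(y)\ge\eps\,\cI\big(W(v,y,\eps)\big).
\end{equation}
By (a) and (b), the window $W(0,y,\eps)$ satisfies $(\mathrm T_\sigma)$, and $(\mathrm D_m)$ with $m(r)=(M(y+\eps r)-M(y))/\eps$.

\medskip\noindent\emph{The narrow scales.} Let $y_0$ and $y_*$ be the largest zeros of $M$ and $\Gamma$ respectively, so that $y_0\le y_*$. Apply Lemma \ref{projLem} to $W(0,y_0,y_*-y_0)$. We find $y_1\in[y_0,y_*]$ with
\begin{equation}\label{headBd}
I_0(y_*)-I_0(y_0)\ge M(y_1)+\sigma(y_1-y_0)+y_*-y_1.
\end{equation}
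(If $y_0=y_*$, take $y_1=y_0$.) Put $F(y)=I_0(y)-y$. It remains to show that $F(1)-F(y_*)\ge\Gamma(1)$, and we may assume that $y_*<1$.

\medskip\noindent\emph{Multilinear Kakeya at a broad scale.} Call $y<1$ \emph{broad} if $\Gamma(y+r)>\Gamma(y)$ for all $r>0$. Thus $y_*$ is the first broad scale. Let $y$ be broad and $y'>y$. In the window $W(0,y,y'-y)$, take three copies $\omega^1,\omega^2,\omega^3$ of the slope, as in Lemma \ref{triLem}. By (b), with probability $1-o(1)$ they are $\delta^{o(1)}$-separated. By (c) with $b=\omega^1$, the lines from $\omega^1$ to the other two then make an angle at least $\delta^{o(1)}$. Lemma \ref{triLem} and \eqref{windowBd} give $I_0(y')-I_0(y)\ge2\sigma(y'-y)$. Since $\sigma>1/2$,
\begin{equation}\label{broadBd}
F(y')\ge F(y)\qquad\text{whenever $y$ is broad and $y'>y$.}
\end{equation}

\medskip\noindent\emph{The extra gain.} Let $A$ be the set where $\Gamma'$ exists and is positive. We claim that
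\begin{equation}\label{gainBd}
F'\ge\Gamma'\quad\text{almost everywhere on }A.
\end{equation}
Define
\[
\Delta(v,y,\eps)=\lim I(\omega_{y+\eps};V_{v+\eps,y}|V_{v,y},Z).
\]
This equals $\psi(v)-\psi(v+\eps)$, where $\psi(v)=\lim H(\omega_{y+\eps}|V_{v,y},Z)$ is nonincreasing with values in $[0,2\eps]$. Hence $\int\Delta\,dv\le2\eps^2$. So there is a sequence $\eps_k\to0$ with $\Delta(v,y,\eps_k)/\eps_k\to0$ for almost every $(v,y)$.

Since $S(r)\ge\sigma r$, the set where $S'>1/2$ has positive measure in every neighborhood of $0$. We can therefore choose $v$ arbitrarily small, with $S'(v)>1/2$, so that this convergence holds for almost every $y<1-v$. Fix such a $y\in A$ at which $I_v$ is differentiable, and put $g=\Gamma'(y)$.

For each $k$, take the window $W(v,y,\eps_k)$ sufficiently far along the original sequence. The resulting sequence of configurations satisfies the hypotheses of Lemma \ref{localLem}. Indeed, $(\mathrm T_{1/2})$ follows from (a) and $S'(v)>1/2$. Condition $(\mathrm D_m)$ follows from (b) and the monotonicity of $M-2\Gamma$. The near independence is the statement $\Delta/\eps_k\to0$, and the condition on $e$ follows from (b) and (c). By \eqref{windowBd}, $I_v'(y)\ge1+g$.

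Thus $I_v(y'')-I_v(y')\ge\int_{A\cap[y',y'']}(1+\Gamma')$ whenever $y'<y''<1-v$. Letting $v\to0$ and differentiating proves \eqref{gainBd}.

\medskip
Finally, let $F_*(y)=\min_{y'\ge y}F(y')$. This function is nondecreasing and Lipschitz. By \eqref{broadBd} it agrees with $F$ on $A\cup\{y_*\}$, so $F_*'=F'$ almost everywhere on $A$. Hence
\[
F(1)-F(y_*)=F_*(1)-F_*(y_*)\ge\int_A\Gamma'=\Gamma(1).
\]
Together with \eqref{headBd}, this is \eqref{incBd}.
\end{proof}

\section{Decoupling along a random wave packet}\label{decSec}
Suppose that Theorem \ref{weightedThm} is false. Then for some small $\eps>0$ there are arbitrarily large $R$, and corresponding $\mu$ and $f$, with
\begin{equation}\label{counter}
\|f\|_2=1,\qquad\int|Ef|^2d\mu\ge R^{\sigma+\eps},\qquad\sigma=\tfrac23(\alpha-1)+\eps.
\end{equation}
The hypothesis $\alpha\ge7/4$ is used only to ensure that $\sigma>1/2$. We will build a configuration from \eqref{counter} and contradict Proposition \ref{incProp}.

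Fix a large integer $J$. After enlarging $R$ by a factor $O_J(1)$, we may write $R=K^{2J}$ with $K$ a power of $2$. Put $\eta=1/J$ and $L=K^\eta$. We write $A\lessapprox B$ for $A\le C_JL^CB$, where $C$ is absolute. By splitting $f$, we may assume that $\xi\mapsto-\nabla\phi(\xi)$ is a diffeomorphism near $\operatorname{supp}f$, and that it maps $\operatorname{supp}f$ into one dyadic unit square.

For $0\le j\le J$, a \emph{cap} of level $j$ is a dyadic square $\tau$ of side $K^{-j}$. Let $\omega_\tau$ be its corner, and let $f_\tau$ be the restriction of $f$ to $\{-\nabla\phi\in\tau\}$. The $\tau$-coordinates of $(x,t)$ are
\[
\big(K^{-j}(x-t\omega_\tau),\ K^{-2j}t\big).
\]
In these coordinates, a \emph{cell} is a unit lattice cube and a \emph{block} is a lattice cube of side $K^2$. Cells and blocks carry the label $\tau$. Fix a Schwartz function $\chi$ with compact Fourier support whose integer translates sum to $1$, and let $\chi_\square$ be the translate associated with the cell $\square$.

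The \emph{amplitude} of $\square$ is $A(\square)=\sup_{L\square}|Ef_\tau|$, where $L\square$ is the concentric dilate. A cell of level $j$ is \emph{significant} if $A(\square)\ge R^{-10-j}$. In that case $|\chi_\square Ef_\tau|\lesssim_JA(\square)|\chi_\square|^{1/2}$ everywhere.

Let $B$ be a block with cap $\tau$ of level $j<J$. Its \emph{children} are the significant cells $\square'$ of level $j+1$, with cap $\tau'\subset\tau$, such that $L\square'$ meets $2LB$. In $\tau$-coordinates a child is a $K\times K\times K^2$ tube, so each cell is a child of $\lessapprox1$ blocks. If $\square\subset B$ is significant and $R$ is large, then
\begin{equation}\label{childSum}
\sup_{L\square}\Big|\sum_{\text{children }\square'}\chi_{\square'}Ef_{\tau'}\Big|\ge\tfrac12A(\square).
\end{equation}

We assign a \emph{type} to every significant cell, working downwards from level $J$. At level $J$, the type is the dyadic size of the amplitude. Suppose that types have been assigned at level $j+1$, and let $B$ be a block of level $j$. Sort the children of $B$ by type. Then sort them by the dyadic size $m$ of the number of children of that type with the same cap.

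Each resulting group has a set $\mathcal N$ of caps, which we divide further. For each direction, tile the plane by parallel strips of width $K^{-j-1}$, and assign a cap to the strip containing its corner. Choose a direction and $N\ge1$ of its strips so as to maximize $\#\mathcal N'/N^\eta$, where $\mathcal N'$ is the set of caps of $\mathcal N$ in these strips. Remove $\mathcal N'$ and repeat. Since $O(K)$ strips cover everything, each step removes a fraction $\gtrsim L^{-1}$ of the remaining caps.

In this way the children of $B$ are partitioned into $\lessapprox1$ \emph{classes}. A class has $\sim\nu$ caps, contained in $N$ parallel strips, and $\sim m$ cells in each cap. By maximality, any $N'$ parallel strips contain at most a fraction $(N'/N)^\eta$ of its caps. Call a strip \emph{heavy} if it contains more than a fraction $L/N$ of them. Each direction has fewer than $N/L$ heavy strips, so
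\begin{equation}\label{heavy}
\text{the heavy strips of any one direction contain at most a fraction $L^{-\eta}$ of the caps.}
\end{equation}

For a class $\cC$, put $F_\cC=\sum_{\square'\in\cC}\chi_{\square'}Ef_{\tau'}$ and $F_\cC(\square)=\sup_{L\square}|F_\cC|$. By \eqref{childSum}, for each significant $\square\subset B$ we can select a class $\cC(\square)$ with
\begin{equation}\label{dominant}
A(\square)\lessapprox F_{\cC(\square)}(\square).
\end{equation}
The type of $\square$ records the dyadic size of $A(\square)$, the dyadic sizes of $m,\nu,N$ for this class, and the type of its members. There are $(\log R)^{O_J(1)}$ types.

\begin{lem}\label{stepLem}
Let $\cC$ be a class of children of a block $B$ of level $j$, with amplitudes $\sim A$. Then, with $\square$ ranging over the cells of $B$,
\begin{align}
F_\cC(\square)&\lessapprox\nu A,&\sum_{\square\text{ with a given time interval}}F_\cC(\square)^2&\lessapprox\nu mK^2A^2,\label{easyStep}\\
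\sum_\square F_\cC(\square)^4&\lessapprox\nu^2mK^4A^4,&\sum_\square F_\cC(\square)^6&\lessapprox N^2\nu^3mK^4A^6.\label{decStep}
\end{align}
If $j<2$, an additional factor $K^{O(1)}$ is allowed in \eqref{decStep}.
\end{lem}
\begin{proof}
Work in $\tau$-coordinates, and write $F=F_\cC=\sum_{\tau'}F_{\tau'}$, grouping by caps. We have
\[
\|F_{\tau'}\|_\infty\lessapprox A,\qquad\|F_{\tau'}\|_q^q\lessapprox mK^4A^q\ \ (q=4,6),\qquad\|F_{\tau'}(\cdot,t)\|_2^2\lessapprox mK^2A^2.
\]
After a modulation, $F$ has bounded Fourier support. So the three sums are $\lessapprox\sup_t\|F(\cdot,t)\|_2^2$, $\|F\|_4^4$ and $\|F\|_6^6$ respectively. The spatial Fourier supports of the $F_{\tau'}$ have bounded overlap, which gives \eqref{easyStep}. For $j<2$, \eqref{decStep} follows from the triangle inequality.

Let $j\ge2$. By Taylor's theorem, after a bounded linear change of variables the $F_{\tau'}$ have Fourier support in boundedly overlapping boxes of size $\sim K^{-1}\times K^{-1}\times K^{-2}$ along the paraboloid. The Bourgain--Demeter theorem \cite{BD} states that, for such boxes along the paraboloid in $\RR^d$ and $q=2(d+1)/(d-1)$,
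\[
\Big\|\sum F_{\tau'}\Big\|_q\lesssim_\eta K^\eta\Big(\sum\|F_{\tau'}\|_q^2\Big)^{1/2}.
\]
The case $d=3$ gives the $L^4$ bound.

For the $L^6$ bound, write $F=\sum_{i=1}^NF_i$, grouping by strips. The $F_i$ have Fourier support in boundedly overlapping parallel slabs. Interpolation between $L^2$ and $L^\infty$ gives $\|F\|_6\lesssim N^{1/3}(\sum\|F_i\|_6^2)^{1/2}$. Each $F_i$ has Fourier support within $O(K^{-2})$ of a cylinder over a parabola. Now apply the case $d=2$ and Fubini's theorem to each $F_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weightedThm}]
Until we rescale below, logarithms and entropies are to base $K$. We take $R$ so large in terms of $J$ that factors $C_J(\log R)^{C_J}$ are at most $L$.

\medskip\noindent\emph{The random wave packet.} By \eqref{counter} and pigeonholing, there is a set $\mathcal X$ of level $0$ cells, all of one type, with $\mu(\square)\sim\lambda$ and amplitude $\sim A_0$, such that $R^{\sigma+\eps}\lessapprox\lambda A_0^2\#\mathcal X$. Here $\lambda\lesssim1$, and a ball of radius $r\ge1$ meets $O(r^\alpha/\lambda)$ of these cells.

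Choose $\square_0$ uniformly from $\mathcal X$. Given $\square_0,\ldots,\square_j$, choose $\square_{j+1}$ uniformly from $\cC(\square_j)$. Let $\tau_j$ be the cap of $\square_j$, and let $\cC_j$ denote the class $\cC(\square_j)$ together with its block. Because types are fixed, the dyadic parameters $A_j,m_j,\nu_j,N_j$ at step $j$ are deterministic.

Let $z$ be the center of $\square_0$, and let $T_i$ be the dyadic interval of length $K^{2i}$ containing its time coordinate. Summing the displacements at each step shows that $z\in O(LK)\,\square_j$. It also shows that the time coordinates of $z$ and $\square_j$ differ by $O(LK^{2j})$.

Choose an event $\Omega$, of probability at least $(\log R)^{-O_J(1)}$, on which the probabilities of the observed values of all the variables $\square_j$ and $(\square_j,T_i)$ have fixed dyadic sizes. Entropies will be computed conditionally on $\Omega$. If a conditional probability was always at most $q$, then the corresponding conditional entropy is now at least $\log(1/q)-\log(1/\PP(\Omega))$.

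\medskip\noindent\emph{Entropy inequalities.} Define
\begin{gather*}
G_j=H(\square_j)+2\log A_j+2j,\qquad c_j=2-G_j+G_{j+1},\\
n_j=\log\nu_j,\qquad w_j=2\log(A_j/A_{j+1})-n_j,\qquad g_j=\min\{\log N_j,\,n_j/2\}.
\end{gather*}
The cell $\square_{j+1}$ determines $\cC_j$ up to $\lessapprox1$ possibilities. Hence
\begin{equation}\label{transition}
H(\square_{j+1},T)=H(\cC_j,T)+\log(\nu_jm_j)+O(\eta)
\end{equation}
for any function $T$ of $\square_0$. Taking $T$ constant gives
\[
H(\square_j|\cC_j)=4-c_j-w_j+\log m_j+O(\eta).
\]
By \eqref{dominant}, the bounds \eqref{decStep} control the number of values of $\square_j$ given $\cC_j$. They yield $w_j\le c_j$ and $w_j\le\log N_j+c_j/2$, up to errors $O(\eta)$. The first bound in \eqref{easyStep} yields $w_j\le n_j+O(\eta)$. Since $\min\{n_j,c_j\}\le(n_j+c_j)/2$, we have
\begin{equation}\label{wBd}
w_j\le\min\{n_j,\ g_j+c_j/2\}+O(\eta),
\end{equation}
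with error $O(1)$ when $j<2$.

If $i\le j$, then $T_i$ determines the time interval of $\square_j$ up to $O(L)$ possibilities. So the second bound in \eqref{easyStep}, with \eqref{dominant} and \eqref{transition}, shows that
\[
H(\square_j,T_i)+2\log A_j+2j
\]
decreases by at most $O(\eta)$ when $j$ increases by one. Summing,
\begin{equation}\label{timeBd}
G_i-G_j\le H(T_i|\square_j)+O(1)\le2(j-i)+O(1),\qquad i\le j.
\end{equation}

By Plancherel's theorem and the bounded Fourier support of $Ef_\tau$ in $\tau$-coordinates, the level $J$ cells with a given time interval satisfy $\sum A(\square)^2K^{2J}\lessapprox\|f\|_2^2$. Hence $G_J\le O(1)$. On the other hand, $G_0\ge2J(\sigma+\eps)+\log(1/\lambda)-O(1)$.

Choose $D\in\{0,\ldots,J\}$ to maximize $G_0-G_D-2\sigma D$. Comparing with $J$ and using \eqref{timeBd}, we see that $D\ge\eps J$ for large $J$. Moreover,
\begin{equation}\label{topScale}
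G_0-G_D\ge2\sigma D+\log(1/\lambda),\qquad G_j-G_D\ge2\sigma(D-j)\quad(j\le D).
\end{equation}

At step $j$, each cap is chosen with probability $O(1/\nu_j)$, whatever the past. Thus $H(\square_D|\square_0)\ge\sum_{j<D}n_j-O(1)$. Since $H(\square_j)-H(\square_{j+1})=4-c_j-w_j-n_j$, it follows that
\[
H(\square_0|\square_D)\ge2D+G_0-G_D-\sum_{j<D}w_j-O(1).
\]
Fix $k\le D$. Use the first bound in \eqref{wBd} for $j<k$ and the second for $j\ge k$. By \eqref{topScale}, $\sum_{k\le j<D}c_j\le2(1-\sigma)(D-k)$, and so
\begin{equation}\label{tubeBd}
H(\square_0|\square_D)\ge(2+2\sigma)D+\log\frac1\lambda-\sum_{j<k}n_j-\sum_{k\le j<D}g_j-(1-\sigma)(D-k)-O(1).
\end{equation}

\medskip\noindent\emph{The configuration.} Put $\delta=K^{-D}$. Let $Z$ be the lattice cube of side $\delta^{-2}$ containing $z$. Let $p$ be the image of $z$ when $Z$ is rescaled to the unit cube, and let $\omega=\omega_{\tau_D}$. We use the law conditioned on $\Omega$. Now let $J\to\infty$, with $R$ sufficiently large at each stage, and return to logarithms to base $1/\delta$. Errors that were $O(1)$ become $o(1)$, and $(\ell_1,Z)$ is equivalent to $\square_D$. Along a subsequence, the limits
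\[
M(y)=\lim\frac1D\sum_{j<yD}n_j,\qquad\Gamma(y)=\lim\frac1D\sum_{j<yD}g_j
\]
exist. Since $0\le2g_j\le n_j\le2$, they have the properties required in Proposition \ref{incProp}.

We check (a)--(c). The variable $t_r$ corresponds to $T_i$ with $i=(1-r/2)D+O(1)$. By the choice of $\Omega$ and (iii), along a subsequence $\iota(t_r|\ell_1,Z)$ converges in probability to a deterministic Lipschitz function $S(r)$. By \eqref{timeBd} and \eqref{topScale}, $S(r)\ge\sigma r$. This is (a). Condition (b) follows from the bound $O(1/\nu_j)$ on the probability of each cap, together with (iii).

For (c), fix $0<\kappa<r$, and consider the steps $j$ with
\[
(y+\kappa)D+2\le j\le(y+r)D-2.
\]
First use the unconditioned law, with $b$ sampled by the given rule. Revealing $b$ does not change the transition probabilities at these steps. Let $v_j$ be the direction from $b$ to $\omega_{\tau_j}$. Let $\Omega_b$ be the event that at none of these steps does $\tau_{j+1}$ lie in a heavy strip of direction $v_j$. By \eqref{heavy}, $\PP(\Omega_b^c)\lesssim JL^{-\eta}$, which is $o(\PP(\Omega))$.

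A value of $e_r$ confines $\omega$ to a sector with vertex $b$, aperture $O(\delta^r)$ and length $O(\delta^y)$. If $|\omega-b|\ge\delta^{y+\kappa}$, then the caps of level $j+1$ in $\tau_j$ that meet this sector lie in $O(1)$ strips of direction $v_j$. A strip that is not heavy is chosen with probability $O(L/N_j)$. Hence, given $(p,\omega_y,Z,b)$, the probability that $\Omega_b$ holds, $|\omega-b|\ge\delta^{y+\kappa}$, and $e_r$ takes a given value is at most
\[
\prod_jO(L/N_j)\le\delta^{\Gamma(y+r)-\Gamma(y+\kappa)-o(1)}.
\]
Conditioning on $\Omega$ increases this by at most a factor $L$, apart from values of $(p,\omega_y,Z,b)$ of conditional probability $o(1)$. Apply (iv) and let $\kappa\to0$ to obtain (c).

\medskip\noindent\emph{Conclusion.} Let $y_0\le y_1$ be given by Proposition \ref{incProp}. The pair $(\ell_{y_0},Z)$ confines $z$ to a tube of length $\delta^{-2}$ and width $O(\delta^{y_0-2})$. This tube is covered by $O(\delta^{-y_0})$ balls of radius $\delta^{y_0-2}$, so the ball condition gives
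\[
H(p|\ell_{y_0},Z)\le\log(1/\lambda)+\alpha(2-y_0)+y_0+o(1).
\]
Subtract \eqref{tubeBd}, with $k=\lfloor y_1D\rfloor$, to get
\[
I(p;\ell_1|\ell_{y_0},Z)\le(\alpha-1)(2-y_0)-2\sigma+M(y_1)+(1-\sigma)(1-y_1)+\Gamma(1)+o(1).
\]
When we compare this with \eqref{incBd}, the terms involving $M$, $\Gamma$ and $y_1$ cancel. What remains is
\[
\sigma(3-y_0)\le(\alpha-1)(2-y_0).
\]
Thus $\sigma\le\frac23(\alpha-1)$, which contradicts \eqref{counter}.
\end{proof}

\section{Proofs of Theorem \ref{decayThm} and Corollary \ref{schrodCor}}\label{finalSec}
\begin{proof}[Proof of Theorem \ref{decayThm}]
After a partition of unity and a rotation, we may assume that $\Sigma$ is the graph of a function $\phi$ as in Theorem \ref{weightedThm}. Let $\mu$ be as in the definition of $\beta(\alpha,\Sigma)$. Theorem \ref{weightedThm} applies to the measure $A\mapsto R^\alpha\mu(A/R)$, and gives
\[
\int|Ef(Rz)|^2\,d\mu(z)\lesssim R^{-\frac{\alpha+2}3+\eps}\|f\|_2^2.
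\]
Since $\mu$ has mass at most $1$, Cauchy--Schwarz and duality give $\beta(\alpha,\Sigma)\ge(\alpha+2)/3$. If $\alpha<7/4$, the same argument with Theorem \ref{weightedThm} applied at exponent $7/4$ gives the bound $\alpha-1/2$ stated in the introduction.

For the reverse inequality we recall the example from \cite{Du}. Let $c$ be a small constant and $q=R^{(5-2\alpha)/6}$. Let $X$ be the $c$-neighborhood of $q\ZZ\times[0,R^{1/2}]\times q^2\ZZ$, intersected with $B(0,R)$. Then $|X|\sim R^\alpha$. For $1\le r\le R$,
\[
|X\cap B_r|\lesssim(1+r/q)\min\{r,R^{1/2}\}(1+r/q^2)\lesssim r^\alpha.
\]
By log-convexity it suffices to check the last inequality at $r=1$, $R^{1/2}$ and $R$. So a constant multiple $\mu$ of normalized Lebesgue measure on $X/R$ is admissible. We have $|\widehat\mu(R\xi,R|\xi|^2)|\gtrsim1$ whenever $|\xi|\le1$, $\operatorname{dist}(\xi_1,q^{-1}\ZZ)\le c/R$ and $|\xi_2|\le cR^{-1/2}$. These $\xi$ form a set of measure $\sim qR^{-3/2}=R^{-(\alpha+2)/3}$.
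\end{proof}

\begin{proof}[Proof of Corollary \ref{schrodCor}]
The lower bound is the theorem of Luc\`a and Rogers \cite{LR}, and the upper bound is trivial for $s=1/3$. Let $1/3<s<3/8$ and $4-6s<\alpha\le2$, so that $\alpha>7/4$. Let $\mu$ be a measure on $B(0,R)\subset\RR^2$ with $\mu(B_r)\le r^\alpha$. For any measurable function $t(x)\in(0,R)$, the image of $\mu$ under $x\mapsto(x,t(x))$ obeys the same ball condition in $\RR^3$. Theorem \ref{weightedThm} therefore gives
\[
\Big\|\sup_{0<t<R}|e^{it\Delta}g|\Big\|_{L^2(\mu)}\lesssim R^{\frac{\alpha-1}3+\eps}\|g\|_2,\qquad\operatorname{supp}\widehat g\subset B(0,1).
\]
We now use the standard reduction by Littlewood--Paley decomposition, time localization and rescaling; see \cite[Section 2]{DZ} and \cite{BBCR}. It converts such an estimate with exponent $\kappa$ into the bound $d(s)\le\alpha$ for all $s>\kappa+1-\alpha/2$. For $\kappa=(\alpha-1)/3$ this condition reads $s>(4-\alpha)/6$, which holds by our choice of $\alpha$. Letting $\alpha\downarrow4-6s$ completes the proof.
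\end{proof}

\begin{thebibliography}{99}
\bibitem{BBCR} J.~A. Barcel\'o, J.~Bennett, A.~Carbery, and K.~M. Rogers. On the dimension of divergence sets of dispersive equations. \emph{Math. Ann.} 349, 2011.
\bibitem{BCT} J.~Bennett, A.~Carbery, and T.~Tao. On the multilinear restriction and Kakeya conjectures. \emph{Acta Math.} 196, 2006.
\bibitem{BD} J.~Bourgain and C.~Demeter. The proof of the $l^2$ decoupling conjecture. \emph{Ann. of Math.} 182, 2015.
\bibitem{BG} J.~Bourgain and L.~Guth. Bounds on oscillatory integral operators based on multilinear estimates. \emph{Geom. Funct. Anal.} 21, 2011.
\bibitem{CV} A.~Carbery and S.~I. Valdimarsson. The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem. \emph{J. Funct. Anal.} 264, 2013.
\bibitem{Ch} P.~Cholak, M.~Cs\"ornyei, N.~Lutz, P.~Lutz, E.~Mayordomo, and D.~M. Stull. Bounding the dimension of exceptional sets for orthogonal projections. \emph{Proc. Amer. Math. Soc.} 154, 2026.
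\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang, and D.~Zakharov. Spread-out Furstenberg sets II: general configurations and fractal restricted projections. arXiv:2610.13682.
\bibitem{CS} M.~Cs\"ornyei and D.~M. Stull. Hyperplane incidences and distance sets in higher dimensions. arXiv:2609.38742.
\bibitem{Du} X.~Du. Upper bounds for Fourier decay rates of fractal measures. \emph{J. London Math. Soc.} 102, 2020.
\bibitem{DGL} X.~Du, L.~Guth, and X.~Li. A sharp Schr\"odinger maximal estimate in $\RR^2$. \emph{Ann. of Math.} 186, 2017.
\bibitem{DGOWWZ} X.~Du, L.~Guth, Y.~Ou, H.~Wang, B.~Wilson, and R.~Zhang. Weighted restriction estimates and application to Falconer distance set problem. \emph{Amer. J. Math.} 143, 2021.
\bibitem{DZ} X.~Du and R.~Zhang. Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions. \emph{Ann. of Math.} 189, 2019.
\bibitem{G} L.~Guth. The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture. \emph{Acta Math.} 205, 2010.
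\bibitem{GIOW} L.~Guth, A.~Iosevich, Y.~Ou, and H.~Wang. On Falconer's distance set problem in the plane. \emph{Invent. Math.} 219, 2020.
\bibitem{LR} R.~Luc\`a and K.~M. Rogers. A note on pointwise convergence for the Schr\"odinger equation. \emph{Math. Proc. Cambridge Philos. Soc.} 166, 2019.
\bibitem{M} P.~Mattila. Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets. \emph{Mathematika} 34, 1987.
\bibitem{OS1} T.~Orponen and P.~Shmerkin. Projections, Furstenberg sets, and the $ABC$ sum-product problem. arXiv:2301.10199.
\bibitem{OS2} T.~Orponen and P.~Shmerkin. Spread-out Furstenberg sets I: the sticky case. arXiv:2610.13677.
\bibitem{RW} K.~Ren and H.~Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819.
\bibitem{WW} H.~Wang and S.~Wu. Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities. arXiv:2411.08871.
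\bibitem{W1} T.~Wolff. Decay of circular means of Fourier transforms of measures. \emph{Int. Math. Res. Not.}, 1999.
\bibitem{W2} T.~Wolff. Local smoothing type estimates on $L^p$ for large $p$. \emph{Geom. Funct. Anal.} 10, 2000.
\bibitem{Z} J.~Zahl. Unions of lines in $\RR^n$. \emph{Mathematika} 69, 2023.
\end{thebibliography}
\end{document}
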